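\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{review}[theorem]{Review}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bG}{\mathbf{\Gamma}}
\newcommand{\bD}{\mathbf{\Delta}}
\newcommand{\bP}{\mathbf{\Pi}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\rest}{\restriction}
\newcommand{\cf}{{\rm cf}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\tp}{{\rm tp}}
\newcommand{\dom}{{\rm dom}}
\newcommand{\rge}{{\rm rge}}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\d{\delta}
\def\k{\kappa}
\def\l{\lambda}
\def\s{\sigma}

\title{The strong partition property below the first inaccessible}
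\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jackson conjectured that under ${\sf AD}$ every uncountable regular Suslin cardinal has the strong partition property. We prove this up to the least regular limit of Suslin cardinals, and hence below the first weakly inaccessible cardinal. We also obtain the polarized strong partition relation for every bounded initial segment of these cardinals. The proof does not use descriptions. It rests on a theorem about iterated ultrapowers, which is proved by ruling out club guessing.
\end{abstract}

Much of what is known about the cardinals of a model of determinacy is derived from one combinatorial principle. An uncountable cardinal $\d$ has the \textit{strong partition property} if $\d\rightarrow(\d)^\d_2$. The first example is due to Martin (see \cite{Jackson}).

\begin{theorem}[Martin] Assume ${\sf ZF+AD+DC}$. Then $\omega_1$ has the strong partition property.
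\end{theorem}

Kechris, Kleinberg, Moschovakis and Woodin \cite{KKMW} obtained the property for the ordinals of pointclasses with strong closure properties. Their method applies to regular limits of Suslin cardinals (see also \cite{AJL}). Successor cardinals are harder, because Martin's argument needs a coding of the subsets of $\d$ that is simpler than the one given by the Coding Lemma. Jackson found such codings in the projective hierarchy through a complete analysis of measures (\cite{delta15}, \cite{Jackson}).

\begin{theorem}[Jackson] Assume ${\sf ZF+AD+DC}$. Then each $\d^1_{2n+1}$ has the strong partition property.
\end{theorem}

The $\d^1_{2n+1}$ are the first uncountable regular Suslin cardinals, and Jackson expects the pattern to persist (see \cite[Section 6]{Jackson} and \cite{ICM}).

\begin{conjecture}[Jackson]\label{conj} Assume ${\sf ZF+AD+DC}$. Then every uncountable regular Suslin cardinal has the strong partition property.
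\end{conjecture}

Jackson's analysis extends to the cardinals below $\aleph_{\omega_1}$ (see the introduction of \cite{JKSW}), and he has suggested that it should continue to about the first inaccessible. We know of no published proof of the conjecture at a successor cardinal beyond $\aleph_{\omega_1}$. At that point one first meets a projective-like hierarchy whose base has uncountable cofinality.

In \cite{Sargsyan}, Sargsyan settled a conjecture of Kechris by a method that avoids the analysis of measures. He presented Jackson's global conjectures as a test for such methods, and singled out the coding of subsets of $\omega_1$ by sharps as the tool that has resisted generalization. We construct such codings for a long initial segment of the Suslin cardinals. Let $\Omega$ be the least regular limit of Suslin cardinals. It is weakly inaccessible.

\begin{theorem}\label{main} Assume ${\sf ZF+AD+DC}$. Then every uncountable regular Suslin cardinal $\d\leq\Omega$ has the strong partition property.
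\end{theorem}

The case $\d=\Omega$ is covered by \cite{KKMW}. Below $\Omega$ we prove more. The cardinals in question have the form $\d=\l^+$. We call $[\l,\d)$ a \textit{block}, and put $\d(\a)=\d$ for $\a\in[\l,\d)$. Let $\B_\k$ be the union of the blocks contained in $\k$. A function $H$ on a set of ordinals has the \textit{correct type} if $H(\a)>\sup_{\b<\a}H(\b)$ for all $\a$, and there is a function $H'$ such that $(H'(\a,n):n<\omega)$ strictly increases to $H(\a)$ for all $\a$.

\begin{theorem}\label{polarized} Assume ${\sf ZF+AD+DC}$. Let $\k<\Omega$ be a Suslin cardinal and let $A\subseteq\prod_{\a\in\B_\k}\d(\a)$. There is a sequence of clubs $C_\d\subseteq\d$ such that $A$ contains either all or none of the functions of the correct type in $\prod_{\a\in\B_\k}C_{\d(\a)}$.
\end{theorem}

Restricted to one block, this is the usual club form of the strong partition property. So Theorem \ref{polarized} implies Theorem \ref{main}.

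The proof has three parts. In Section \ref{sec:one} we show that if iterated ultrapowers do not move $\l$ up to $\l^+$, then the subsets of $\l^+$ have a good coding. In Section \ref{sec:generic} we combine such codings at singular limits. In Section \ref{sec:proof} we use the resulting polarized relation on $\B_\k$ to bound the iterated ultrapowers of the next Suslin cardinal. The main new step is Theorem \ref{tame}.

We borrow several ideas. The passage from measures to subsets is Kunen's. Lemma \ref{martintree} is a version of the Kunen and Martin trees. Lemma \ref{count} uses the game of Becker and Kechris \cite{BK}. Lemma \ref{square} is a local form of Jackson's weak square property \cite{WeakSquare}. Lemma \ref{single} adapts two arguments of Martin, which Jackson used in the same way in \cite{JSS} to bound single ultrapowers of limit Suslin cardinals.

We do not prove all of Conjecture \ref{conj}. Our induction stops at $\Omega$, because the proof of Proposition \ref{glue} needs the limit to be singular.

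\section{Conventions and background}\label{sec:background}

Until the last paragraph of the paper we work in $L(\bR)$ and assume ${\sf AD}$. A general reference is \cite{Jackson}.

\begin{review}\label{rev:suslin}\textbf{Suslin cardinals below $\Omega$:}\end{review}

$S(\b)$ is the class of $\b$-Suslin sets, and $S({<}\g)=\bigcup_{\b<\g}S(\b)$. A \textit{limit Suslin cardinal} is a limit of Suslin cardinals. For the following see \cite[Sections 2 and 3]{Jackson} and \cite{Scales}.
\begin{enumerate}
\item The Suslin cardinals are closed under limits. If $\l\geq\omega$ is Suslin and $\cf(\l)=\omega$, the next Suslin cardinal is $\d=\l^+$. If $\k$ is Suslin and $\cf(\k)>\omega$, the next one has cofinality $\omega$. From now on, $[\l,\d)$ always denotes a block.
\item Let $\bG_\d$ be the dual of $S(\l)$, and let $\bD_\d=\bG_\d\cap S(\l)$. A complete $\bG_\d$ set has a $\bG_\d$-scale whose norms have length $\d$ and are bounded on $S(\l)$ subsets. $\bD_\d$ is generated from the open sets by complements and unions of length $<\d$. The lengths of well-founded $S(\l)$ relations are cofinal in $\d$, and are less than $\d$ by the Kunen--Martin theorem. The $\omega$-club filter on $\d$ is a normal measure.
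\item If $\g$ is a limit Suslin cardinal, then $S({<}\g)$ is closed under complements and real quantifiers, and its prewellorderings have length $<\g$. If $\l>\omega$, then $S(\l)=\exists^{\bR}\bP$ for a pointclass $\bP$ that is closed under $\forall^{\bR},\wedge,\vee$ and contains $S({<}\g)$ for every limit Suslin $\g\leq\l$.
\item (Steel; see \cite{Closure} and \cite[Theorem 2.28]{Jackson}.) For each limit $\theta<\Omega$ there is a norm from a set of reals onto $\theta$ that is bounded on every $\b$-Suslin subset of its domain, for all $\b<\cf(\theta)$. We call it a \textit{Steel norm}.
\end{enumerate}

\begin{review}\label{rev:measures}\textbf{Measures:}\end{review}

A \textit{measure} is a countably complete ultrafilter, possibly principal. $j_U$ is the ultrapower map.
\begin{enumerate}
\item (Kunen) The measures on an ordinal $\eta<\Theta$ can be well-ordered, and every countably complete filter on $\eta$ extends to a measure. Consequently, \textit{if $\mathcal A\subseteq\wp(\eta)$ contains a base for every measure on $\eta$, then every $A\subseteq\eta$ is a countable union of members of $\mathcal A$}. Otherwise some measure would contain $A$ and no subset of $A$ from $\mathcal A$.
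\item The Ketonen order is defined by $W'<_kW$ iff $W'=\{X:\{\xi:X\in W_\xi\}\in W\}$ for some measures $W_\xi$ such that $W_\xi$ concentrates on $\xi$. It is well-founded in ${\sf ZF+DC}$ (see \cite[Section 3]{GS}).
\item Let $T$ be a tree on $\omega\times\eta$ with $\eta<\Omega$, and let $\Sigma$ be a set of measures on $\eta^{<\omega}$. A \textit{certificate for $T_x$ on $\Sigma$} assigns an ordinal $e(U)$ to each $U\in\Sigma$ that concentrates on $T_x$, so that $e(U')<j_{U,U'}(e(U))$ whenever $U'$ properly projects to $U$. Here $j_{U,U'}$ is the factor map. If $T_x$ is well-founded, the classes of its rank function form a certificate on all measures. By Martin and Woodin \cite{MW}, $T$ is weakly homogeneous. So there is a countable $\Sigma_T$ such that $T_x$ is well-founded whenever it has a certificate on $\Sigma_T$.
\item If $\k$ is Suslin, $\cf(\k)>\omega$ and $\l$ is the next Suslin cardinal, then $\l\leq\sup_Uj_U(\k)$, where $U$ ranges over measures on $\k$. This is the Martin--Solovay construction. Apply clause 3 to a tree for a complete $S(\k)$ set in which the first ordinal on a branch bounds the others.
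\end{enumerate}

\begin{review}\label{rev:iterated}\textbf{Iterated ultrapowers:}\end{review}

Without choice, a composition of two ultrapowers need not be the ultrapower by the product measure, so we introduce notation for compositions. Let $(U_\xi)$ enumerate the measures on ordinals below $\Omega$. For a relation $X$ on ordinals let
\[ J(X)=\{(\xi,\vec a):\vec a\in j_{U_\xi}(X)\}. \]
Let $I_n$ be the result of applying $J^n$ to the true $0$-ary relation. Its members are $n$-tuples of ordinals, which we call \textit{indices}. For $\iota\in I_n$ let $K_\iota(X)$ be the section $J^n(X)_\iota$. We call $K_\iota$ an \textit{iterated ultrapower of depth $n$}. \L o\'s's theorem gives the following.
\begin{enumerate}
\item Each iterated ultrapower $K$ is elementary on structures whose universe is an ordinal, and commutes with countable unions. In particular it is continuous at ordinals of cofinality $\omega$. For $a<K(\eta)$, the \textit{type} $\tp_K(a)=\{X\subseteq\eta:a\in K(X)\}$ is a measure.
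\item The iterated ultrapowers of depth $n+1$ are the ultraproducts $\prod_\mu K_\a$ of sequences of iterated ultrapowers of depth $n$.
\item If $\iota\in K(I_r)$, then $K'(X)=K(J^r(X))_\iota$ defines an iterated ultrapower, the \textit{extension of $K$ by $\iota$}. Compositions are a special case. If $\iota=K(h)(a)$ and $u=K(f)(a)$, then $\tp_{K'}(u)$ is the limit along $\tp_K(a)$ of the measures $\tp_{K_{h(\xi)}}(f(\xi))$. Hence
\begin{equation}\label{descent}
\text{if } f(\xi)<K_{h(\xi)}(\xi)\text{ for almost all }\xi,\text{ then }\tp_{K'}(u)<_k\tp_K(a).
\end{equation}
\end{enumerate}
Let $\K_\eta$ consist of the iterated ultrapowers obtained when $J$ is restricted to the measures on $\eta$. Put
\[ \cl(\a)=\sup\{K(\a+n):K\in\K_{|\a|},\ n<\omega\}. \]

\begin{definition}
We say $\l$ is \textbf{stable} if $\sup_KK(\l)<\l^+$, where $K$ ranges over all iterated ultrapowers. A union $B$ of blocks is \textbf{coded} if the following hold.
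\begin{itemize}
\item[(C1)] There are sets $E_\a\in\bD_{\d(\a)}$, for $\a\in B$, such that every subset of $B$ has the form $\{\a:x\in E_\a\}$ for some real $x$.
\item[(C2)] $\cl(\a)<\d(\a)$ for $\a\in B$, and for every $H\in\prod_{\a\in B}\d(\a)$ there is a sequence of injections $H(\a)\rightarrow\cl(\a)$, $\a\in B$.
\end{itemize}
A family of subsets of an ordinal is \textbf{$\bD_\d$-coded} if, for one sequence of sets $E_\a\in\bD_\d$, all of its members have the form $\{\a:x\in E_\a\}$.
\end{definition}

The block $[\omega,\omega_1)$ is coded. This is the content of the $\bD^1_1$ coding of subsets of $\omega_1$ and the Kunen tree (\cite[Section 4]{Jackson}). The next lemma is Martin's argument, run on several blocks at once.

\begin{lemma}\label{martin}
Suppose that $B$ is a coded union of blocks. Alternatively, suppose that $B$ is an ordinal below $\l$, that $\wp(\l)$ is $\bD_\d$-coded, and put $\d(\a)=\d$ for $\a\in B$. Then for every $A\subseteq\prod_{\a\in B}\d(\a)$ there are clubs $C_\d$ such that $A$ contains all or none of the functions of the correct type in $\prod_{\a\in B}C_{\d(\a)}$.
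\end{lemma}
\begin{proof}
In either case we can read a real $x$ as a sequence of binary relations $W^x_{\a,n}$, for $(\a,n)\in B\times\omega$. Here $W^x_{\a,n}$ is a relation on a fixed ordinal below $\d(\a)$, and each of its entries is a $\bD_{\d(\a)}$ property of $x$. Every sequence of ordinals $\b_{\a,n}<\d(\a)$ occurs as a sequence of order types. Say $x$ is \textit{good} at $(\a,n)$ if $W^x_{\a,n}$ is a well-order, and call the order type its \textit{value}. Embeddings between these relations are coded by reals in the same way. So by the Kunen--Martin theorem the values at $(\a,n)$ are bounded on every $S(\l)$ set of reals good at $(\a,n)$, where $\l^+=\d(\a)$.

Let I play $x$ and II play $y$. If there is a lexicographically least $(\a,n)$ at which one of them is not good, I wins iff $x$ is good there. Otherwise let $H(\a)$ be the supremum of the values of $x$ and $y$ at the pairs $(\a,n)$. Then II wins iff $H\in A$.

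Suppose II wins by $\tau$; the other case is symmetric. For $\b<\d=\d(\a)$, the set of $x$ that are good with values $\leq\b$ up to and including $(\a,n)$ is in $\bD_\d$. For these $x$, $\tau(x)$ is good at $(\a,n)$, and its values there have a least bound $b(\a,n,\b)<\d$. Let $C_\d$ be the set of limit $\xi\in(\l,\d)$ such that $b(\a,n,\b)<\xi$ whenever $\d(\a)=\d$, $\b<\xi$, and $B\cap\a$ has order type $<\xi$. Given $H$ of the correct type with values in these clubs, let I play values that increase to each $H(\a)$. The outcome is $H$, so $H\in A$.
\end{proof}

\begin{review}\label{rev:generic}\textbf{Generic codes:}\end{review}
\begin{enumerate}
\item We fix a scale $\vec\varphi$ with $\varphi_0$ onto $\Omega$ such that the following holds for every limit Suslin $\g\leq\Omega$. On $\{w:\varphi_0(w)<\g\}$ all norms are below $\g$ and the norm relations are in $S(\g)$, and the restriction of $\varphi_0$ to any $\xi<\g$ is in $S({<}\g)$.

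To obtain it, start with Steel's scale on a universal $\Sigma_1$ set \cite[Theorem 2.1]{Scales}. It is built level by level, and its restriction to the facts witnessed in $J_\a(\bR)$ is a $\Sigma_1(J_\a(\bR))$-scale. The classes $J_\a(\bR)\cap\wp(\bR)$, for $1<\a\leq\Omega$, are the classes $S({<}\g)$. Collapse the triples (level, $n$, value of the $n$th norm), ordered lexicographically, to ordinals. Let $\varphi_0(n^\frown x)$ be the $n$th collapsed norm of $x$, and let $\varphi_{k+1}(n^\frown x)$ be the $k$th.
\item A countable $\s\subseteq\Omega$ is \textit{honest} if each $\xi\in\s$ is $\varphi_0(w)$ for some $w$ all of whose norms lie in $\s$. By Kechris and Woodin \cite{KW} there is a Lipschitz map $G:\Omega^\omega\rightarrow\bR^\omega$ such that $\varphi_0(G(s)(n))=s(n)$ for all $n$ whenever $\rge(s)$ is honest.
\item There is a normal fine measure on $\wp_{\omega_1}(\Omega)$ (\cite{HK}). For a limit Suslin $\g$, let $\nu_\g$ be its projection to $\wp_{\omega_1}(\g)$. It concentrates on honest sets. ``For \textit{almost all} $s\in\g^\omega$'' means for $\nu_\g$-almost every $\s$ and comeager many $s\in\s^\omega$. We write $\s$ for $\rge(s)$.

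If $f$ is ordinal valued, then $p\in\g^{<\omega}$ \textit{decides} $f$ if, for almost every $\s$, $f$ takes a constant value $f_p(\s)$ on comeager many $s\supseteq p$. By normality and the additivity of category, densely many $p$ decide $f$.
\item All functions on $\g^\omega$ or $\wp_{\omega_1}(\g)$, and all sequences of them, are tacitly $\bD^2_1$ in the codes. We let $j_\g$ be the ultrapower by $\nu_\g$ formed with such functions. Since $\bD^2_1$ has the uniformization property, $G$ lets us choose reals as functions of an $s$ with honest range and of an ordinal in that range. We can likewise choose anything coded by a real relative to a fixed $\bD^2_1$ set. By the Coding Lemma this covers subsets of $\Omega$ and sequences of $S({<}\Omega)$ sets. By $\Sigma^2_1$ reflection and the regularity of $\d^2_1$ it covers Steel norms.
\end{enumerate}

\section{Coding one block}\label{sec:one}

\begin{lemma}\label{count}
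Suppose $\eta<\d$ is a Suslin cardinal and $\sup_Uj_U(\eta)<\d$, where $U$ ranges over measures on $\eta$. Then there are at most $\l$ measures on $\eta$.
\end{lemma}
\begin{proof}
There is a scale $\vec\psi$ with $\psi_0$ onto $\eta$ whose norms take at most $\eta$ many values and whose norm relations are in $S(\eta)$. For this, restrict one of the scales in Reviews \ref{rev:suslin} and \ref{rev:generic}. Let $T^0$ be its tree, with all ordinals but the first on each branch relabeled by ordinals below $\eta$. Let $V$ be a tree on $\eta$ for a universal $S(\eta)$ set.

Fix $A\subseteq\eta$. By the Coding Lemma $\psi_0^{-1}[A]\in S(\eta)$. For $\zeta<\eta$ consider the following game. Player I builds $(w,f)\in[T^0]$ with $f(0)=\zeta$. Player II builds reals $w_n$, starting $w_n$ in round $n$, with $w_n\rest n=w\rest n$. She also builds a branch $(w_0,f')\in[T^0]$ with $f'(0)=\zeta$, and branches of $V$ witnessing that $\psi_0(w_0)\in A$ and that $\psi_i(w_n)=\psi_i(w_{n+1})$ for $i\leq n$. The first player to leave a tree loses, and II wins all infinite plays.

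If $\zeta\in A$, then II wins by choosing $w_n$ to realize the current node of I. Conversely, suppose II wins, and let I play some $w$ with $\psi_0(w)=\zeta$ together with its true norms. Lower semicontinuity gives $\zeta\leq\psi_0(w_0)\leq\zeta$, so $\zeta\in A$.

The game is closed, and it is defined from $\zeta$, $T^0$, $V$ and a real. So whether $A\in U$ depends only on that real and on $(j_U(T^0),j_U(V),[{\rm id}]_U)$. This triple therefore determines $U$. It is coded by a subset of a fixed ordinal below $\d$, and $\d$ is measurable, so fewer than $\d$ triples occur.
\end{proof}

For the rest of this section, $\l>\omega$ is stable, and $\vec\psi$, $T^0$, $V$ are as above for $\eta=\l$. Clauses 1 and 2 of the next lemma are also true, trivially, for $\l=\omega$.

\begin{lemma}\label{stable}
\begin{enumerate}
\item There are at most $\l$ measures on $\l$, and at most $\l$ indices for $\K_\l$.
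\item For $\a\in[\l,\d)$, the ordinal $\cl(\a)$ is below $\d$, has cofinality $\omega$, and is fixed by every $K\in\K_\l$.
\item $\wp(\l)$ is $\bD_\d$-coded.
\end{enumerate}
\end{lemma}
\begin{proof}
Stability implies that iterated ultrapowers take sets of size $\l$ to sets of size $\l$. Together with Lemma \ref{count}, this gives clause 1 and $\cl(\a)<\d$. As $\K_\l$ is closed under composition, its members map $\cl(\a)$ into itself. Suppose $\cl(\a)$ had uncountable cofinality $\tau$. Then $\tau<\l$, and $\cl(\a)$ is the limit of ordinals $K_i(\a+n)$, $i<\tau$, with $n$ and the depth fixed. The ultraproduct of the $K_i$ by a uniform measure on $\tau$ sends $\a+n$ to at least $\cl(\a)$, which is impossible. Clause 2 follows.

For clause 3, let $P^0,P^1\subseteq\bR^2$ be disjoint $\bG_\d$ sets that are universal for disjoint pairs of $\bG_\d$ sets. Let $D$ be the set of $x$ such that each $\psi_0^{-1}(\zeta)$ is contained in $P^0_x$ or in $P^1_x$. For $x\in D$ let $A_x=\{\zeta:\psi_0^{-1}(\zeta)\subseteq P^1_x\}$. Every subset of $\l$ is some $A_x$. Since $D\in\bG_\d$, it is an increasing union of sets $D_\xi\in\bD_\d$, $\xi<\d$. On $D_\xi$ both $\zeta\in A_x$ and $\zeta\notin A_x$ are $\bG_\d$ conditions, so $\{A_x:x\in D_\xi\}$ is $\bD_\d$-coded.

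By clause 1 there is $\xi$ such that these sets separate any two measures on $\l$. Let $\mathcal A$ consist of the countable intersections of these sets and their complements. For each measure $U$, the countably complete filter generated by $U\cap\mathcal A$ extends to no measure other than $U$, so it equals $U$. Thus every subset of $\l$ is a countable union of members of $\mathcal A$. The family of such unions is $\bD_\d$-coded.
\end{proof}

In the rest of this section $J$ uses only the measures on $\l$, enumerated by ordinals below $\l$. We identify $\l^{<\omega}$ with $\l$, and fix the following objects.

Let $T$ be a tree on $\omega\times\l$ whose projection is complete for $S(\l)$. The ranks of its well-founded sections are unbounded in $\d$, since $p[T]\notin\bD_\d$. For $\a<\d$ let $t_\a$ be the least node that has rank $\a$ in some $T_x$. For $t<\l$ let $T^0_{<t}$ be the part of $T^0$ with first ordinal below $t$. Choose $\l_1\in(\l,\d)$ in the range of $\cl$ so large that each $t<\l$ is $\psi_0(w)$ for some $w$ such that $(T^0_{<t})_w$ has rank below $\l_1$. Every $K\in\K_\l$ fixes $\l_1$, so indices are tuples of ordinals below $\l_1$.

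Suppose $\iota_1,\dots,\iota_n$ are indices and $b_1,\dots,b_n<\d$ are limit ordinals. A \textit{pattern} for them is a tuple $(\epsilon,\bar b_1,\dots,\bar b_n)$ such that $\epsilon<\l$, the $\bar b_i$ are limit ordinals, and $K_{\iota_i}(e)(\bar b_i)=b_i$ for all $i$, for some increasing continuous $e:\epsilon\rightarrow\d$.

Patterns exist. Take a bijection $\pi$ from $\l$ onto some $\b>\max_ib_i$, and a sequence $(\l^k:k<\omega)$ cofinal in $\l$. In $L[\pi,(\l^k)_k]$ choose a cofinal set $c_\xi\subseteq\xi$ of order type $<\l$ for each limit $\xi<\b$. Let $X_k$ be the set of limit $\xi\in\pi[\l^k]$ such that $c_\xi$ has order type $<\l^k$. For large $k$ we have $b_i\in K_{\iota_i}(X_k)$ for all $i$. Let $e$ enumerate the closure of $\bigcup_{\xi\in X_k}c_\xi$. From now on ``the pattern'' means the least one.

Let $\mathcal R$ be the countable family of relations on $\d$ obtained by closing the following under $J$: the graphs of $\cl$, of $\a\mapsto t_\a$, of $(U,U',\a)\mapsto j_{U,U'}(\a)$, and of the pattern functions. For a tuple $\vec a$ let $\vec a^{\,*}$ be the least primitive recursively closed ordinal above $\vec a$ and $\l_1$ that is closed under $\cl$. It has cofinality $\omega$ and is fixed by $\K_\l$.

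\begin{definition}
A relation $A$ on $\d$ is \textbf{simple} if there are a formula $\phi$, finitely many $\vec R\in\mathcal R$ and a relation $N$ on $\l_1+1$ such that
\[ \vec a\in A\leftrightarrow L_{\vec a^{\,*}}[\vec R,N]\vDash\phi(\vec a). \]
A partial function is simple if its graph is.
\end{definition}

Simple relations are closed under Boolean operations and under quantification below $\vec a^{\,*}$. They are also closed under $J$. Indeed, $j_U(*)(\vec a)\leq j_U(\vec a^{\,*})=\vec a^{\,*}$, so the structure that decides $\vec a\in j_U(A)$ is uniformly definable over the level $\vec a^{\,*}$ built from $J(\vec R)$, $J(\cl)$ and $J(N)$.

By Lemma \ref{stable} a real can code a sequence of parameters $N$. For fixed $a$, the truth of $\phi(a)$ is a Boolean combination of length $<\d$ of the entries of $N$. So the countable unions of simple subsets of $\d$ form a $\bD_\d$-coded family.

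\begin{lemma}\label{martintree}
For every $H:\d\rightarrow\d$ there is a simple partial function $F$ such that whenever $\a\geq\l_1$ and $\b\leq H(\a)$, there is $u<\cl(\a)$ with $F(\a,u)=\b$. Moreover, every club in $\d$ contains a simple club.
\end{lemma}
\begin{proof}
Let $Q$ be the set of $(x,w)$ such that $w\in\dom(\psi_0)$ and $T_x$ is well-founded below the node $\psi_0(w)$. Let $|x,w|$ be the rank of that node, or $0$ if it is not in $T_x$. On an $S(\l)$ subset of $Q$ the ranks for each single node are bounded, and there are only $\l$ nodes. So $|\cdot|$ is bounded on such subsets. Therefore II has a winning strategy $\tau$ in the Solovay game in which I plays $(x,w)$, and if $(x,w)\in Q$, then II must play $y$ such that $p[V_y]$ is a well-founded relation of length $>H(|x,w|)$.

Fix $\a\geq\l_1$. Say $(x,w)$ is \textit{certified} if $(w,f)\in[T^0]$ for some $f$ with $f(0)=t_\a$, and there are certificates, on all measures and with values below $\cl(\a)$, for $(T^0_{<t_\a})_w$ and for the part of $T_x$ comparable with $t_\a$. By the choice of $t_\a$ and $\l_1$, some pair with $|x,w|=\a$ is certified. Put
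\[ (x,w,v)\prec(x,w,v')\ \leftrightarrow\ (x,w)\text{ is certified and }(v,v')\in p[V_{\tau(x,w)}]. \]
This is an existential second order definition over a structure with universe $\cl(\a)$. After forcing with $Coll(\omega,\cl(\a))$ it defines an analytic relation. Let $\dot Z$ name its Kunen--Martin tree, which is a tree on $\omega$.

We claim that $\dot Z$ is forced to be well-founded. If not, take a countable elementary submodel of a large level of $L[\text{the structure},\tau]$ that contains the indices of the two countable sets of measures given by Review \ref{rev:measures}(3). A generic over its collapse yields a descending sequence in $p[V_{\tau(x,w)}]$, where $x$ and $w$ have certificates on these countable sets. Then $\psi_0(w)=t_\a$ and $(x,w)\in Q$, contrary to the choice of $\tau$.

The relation $\prec$ of the extension contains that of the ground model, so $\dot Z$ has nodes of all ranks $\leq H(\a)$. Put $F(\a,u)=\b$ if $u<\cl(\a)$ codes a pair $(p,n)$ such that $p$ forces the node $n$ of $\dot Z$ to have rank $\b$. This is computed from the structure by a recursion of length $\b+1$, so $F$ is simple.

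The range of $F(\a,\cdot)$ is an ordinal in $(H(\a),\d)$. So the set of limit $\b>\l_1$ that lie outside this range for all $\a\in[\l_1,\b)$ is a simple club. If $H(\a)$ is the next point of a club $C$ after $\a$, this simple club is contained in $C$.
\end{proof}

\begin{proposition}\label{oneblock}
If $\l$ is stable, then $[\l,\d)$ is coded.
\end{proposition}
\begin{proof}
Lemma \ref{martintree} gives (C2) for $\a\geq\l_1$. On $[\l,\l_1)$ the function $H$ is bounded, and one injection into $\l$ suffices. For (C1) it is enough to show that every measure $\mu$ on $\d$ has a base of simple sets.

For $\iota\in j_\mu(I_r)$ let $K^\iota$ be the extension of $j_\mu$ by $\iota$. Say $b<j_\mu(\d)$ is \textit{small} if $b\leq j_\mu(\l_1)$, and \textit{$\iota$-generic} if $b\in K^\iota(C)$ for all clubs $C$. Say $b$ is \textit{resolved} if $b=j_\mu(F)(\vec b)$ for a simple $F$ and a tuple $\vec b$ below $j_\mu(*)(b)$ whose entries are small or $\iota$-generic for various $\iota$.

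\medskip\noindent\textit{Claim.} Every $b<j_\mu(\d)$ is resolved.

\smallskip\noindent
Otherwise choose an unresolved $b$ and $K=K^\iota$ with $\tp_K(b)$ Ketonen minimal. Choose a club $C$ with minimum $\l_1$ for which $g=\max(K(C)\cap(b+1))$ is least. Then $g$ is small or $\iota$-generic, so $g+\omega\leq b$. Apply Lemma \ref{martintree} to the function giving the next point of $C$. We get $b=K(F)(g,u)$ with $u<K(\cl)(g)$.

Take the least such $u$. Then take the least index $\iota'$ witnessing that $u<K(\cl)(g)$, and let $K'$ be the extension of $K$ by $\iota'$. Now $g$, $u$ and $\iota'$ all have the form $K(f)(b)$, so (\ref{descent}) gives $\tp_{K'}(u)<_k\tp_K(b)$. Hence $u$ is resolved. Since $b=j_\mu(J^r(F))(\iota,g,u)$ and $J^r(F)$ is simple, $b$ is resolved too. This proves the claim.

\medskip
Write $[{\rm id}]_\mu=j_\mu(F)(\vec z,b_1,\dots,b_n)$ as in the claim. Here $\vec z$ is small and includes indices $\iota_i$ such that $b_i$ is $\iota_i$-generic. Fix $A\in\mu$.

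For each tuple $\vec\zeta\leq\l_1$ of the shape of $\vec z$, let $K_1,\dots,K_n\in\K_\l$ be the iterated ultrapowers it indexes. For each possible pattern $(\epsilon,\bar b_1,\dots,\bar b_n)$, partition the functions $H:\epsilon\rightarrow\d$ of the correct type according to whether
\[ F(\vec\zeta,K_1(\hat H)(\bar b_1),\dots,K_n(\hat H)(\bar b_n))\in A,\qquad\text{where }\hat H(\xi)=\sup H[\xi]. \]
Each partition has a homogeneous club by Lemma \ref{martin}. One club $C$ is homogeneous for all $\l$ of them. Indeed, every club contains the closure points of a strategy for II in a Solovay game. The Coding Lemma selects an $S(\l)$ set of such strategies that has a suitable member for each partition, and by boundedness their common closure points form a club.

Let $C(\xi)$ be the $\xi$th element of $C$, and let $C'$ be a simple club of fixed points of $\xi\mapsto C(\omega\cdot\xi)$. Suppose $\b_i\in K_i(C')$ for all $i$, and let $e$ witness their pattern. The function $H(\xi)=C(\omega\cdot(e(\xi)+1))$ has the correct type, and $K_i(\hat H)(\bar b_i)=\b_i$. So whether $F(\vec\zeta,\vec\b)\in A$ depends only on $\vec\zeta$ and the pattern. It follows that
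\[ A_1=\{(\vec\zeta,\vec\b):\b_i\in K_i(C')\text{ for all }i,\text{ and }F(\vec\zeta,\vec\b)\in A\} \]
is simple. Also $(\vec z,\vec b)\in j_\mu(A_1)$. The set of $a$ that are the image under $F$ of a tuple in $A_1$ below $a^*$ is therefore a simple subset of $A$ that belongs to $\mu$.
\end{proof}

\section{Generic choices}\label{sec:generic}

We cannot choose codings for uncountably many blocks. We choose them generically instead, and this section shows that nothing is lost. Let $\xi^\dagger$ be the least limit of limit Suslin cardinals above $\xi$. It has cofinality $\omega$. Below, $\g<\Omega$ is a limit Suslin cardinal.

\begin{lemma}\label{sections}
There are, uniformly in $\g$, a set $D^\g\subseteq\bR$ and partial functions $Y_r:\g^\omega\rightarrow\bR$, $r\in D^\g$, with the following properties.
\begin{enumerate}
\item Each $Y_r$ is defined for almost all $s$.
\item Every real valued function that is defined for almost all $s$ extends some $Y_r$.
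\item $D^\g$ and the relation ``$r\in D^\g$, $w$ codes $s$, and $Y_r(s)=y$'' are in $S({<}\g^\dagger)$.
\end{enumerate}
Consequently $j_\g(\b)<\g^\dagger$ for all $\b<\g^\dagger$.
\end{lemma}
\begin{proof}
Consider games in which I and II alternately play nonempty finite sequences from $\g$, forming $s$, and II plays one digit of a real $y$ at each move. Given a strategy for II, collect the pairs $(s,y)$ arising from plays by it in which $\rge(s)$ is honest. Almost all $s$ occur, because if $\s$ is closed under the strategy, then comeager many $s\in\s^\omega$ arise from plays by it. Strategies are subsets of $\g$, so the Coding Lemma codes them by reals. Let $D^\g$ be the set of codes $r$ for which the collected pairs form a function $Y_r$. Clause 3 holds because everything is projective in the scale restricted to $\g$.

For clause 2, fix $f$. Declare that II loses iff $G(s)$ codes a sequence $s'$ with honest range such that $f(s')$ is undefined or differs from $y$. The payoff is Suslin and co-Suslin, so the game is determined (\cite{KKMW}). Given a strategy for I, take an honest $\s$ that is closed under it and such that $\dom(f)$ is comeager in $\s^\omega$. Then $f$ is continuous on a comeager set of enumerations of $\s$, and II can steer $s$ into this set while playing $f(s)$. So II has a winning strategy, and its code is as required.

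Finally, members of $j_\g(\b)$ are represented by reals in $D^\g$, and one function is below another almost everywhere iff it is so on the domain of some $Y_r$. So $j_\g(\b)$ is the length of a prewellordering in $S({<}\g^\dagger)$.
\end{proof}

\begin{lemma}\label{square}
Let $W$ be a measure on an ordinal below $\Omega$, and let $\theta_\xi<\Omega$ be limit ordinals with $\cf(\theta_\xi)\leq\xi$. There is a sequence $(A_\xi)$ such that, for $W$-almost every $\xi$, $A_\xi$ is cofinal in $\theta_\xi$ and has order type $<\xi^\dagger$.
\end{lemma}
\begin{proof}
Suppose not. Given $\xi$, let $\g$ be the least limit Suslin cardinal above $\xi$. Let $\g^*<\xi^\dagger$ be the least Suslin cardinal $\geq\g$ such that the relation in Lemma \ref{sections}(3) is $\g^*$-Suslin. Put $v_\xi=\sup j_\g[\theta_\xi]$.

Consider sequences of functions $d_\xi:\wp_{\omega_1}(\g)\rightarrow\theta_\xi+1$ such that $[d_\xi]\geq v_\xi$ for almost every $\xi$. Choose one that minimizes the class of $\xi\mapsto[d_\xi]$ modulo $W$. Then $d_\xi(\s)$ is almost always a limit ordinal. In each of two cases we find a smaller sequence.

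\medskip\noindent\textbf{Case 1.} $\cf(d_\xi(\s))\leq\g^*$ for almost every $\xi$ and $\s$.

Choose cofinal maps $c_{\xi,s}:\g^*\rightarrow d_\xi(\s)$. For $[i]\in j_\g(\g^*)$ and $p$ deciding $s\mapsto c_{\xi,s}(i(\s))$, let $b(p,[i])$ be the class of the resulting function of $\s$. For each $b(p,[i])<v_\xi$, put into $A_\xi$ the least $\b$ with $b(p,[i])\leq j_\g(\b)$. Then $A_\xi\subseteq\theta_\xi$ has size $<\xi^\dagger$. By our assumption, $\b_\xi=\sup A_\xi<\theta_\xi$ for almost every $\xi$.

Let $i(s)$ be least such that $c_{\xi,s}(i(s))>\b_\xi$. Let $p$ be least deciding both $i(s)$ and $c_{\xi,s}(i(s))$, and let $d'_\xi(\s)$ be the decided value of the latter. Then $[d'_\xi]=b(p,[i_p])>j_\g(\b_\xi)$. So $v_\xi\leq[d'_\xi]<[d_\xi]$.

\medskip\noindent\textbf{Case 2.} $\cf(d_\xi(\s))>\g^*$ for almost every $\xi$ and $\s$.

If $c:\g\rightarrow\theta_\xi$ is cofinal, then $\s\mapsto\sup c[\s]$ represents $v_\xi$ by normality. Its values almost always have cofinality $\omega$, so $v_\xi<[d_\xi]$. Choose Steel norms $\rho_{\xi,s}$ onto $d_\xi(\s)$. Let $Z_\xi$ be the set of $r\in D^\g$ such that, for some $v$ representing $v_\xi$, we have $\rho_{\xi,s}(Y_r(s))=v(\s)$ for all $s\in\dom(Y_r)$. By Lemma \ref{sections}, $Z_\xi\neq\emptyset$. The Uniform Coding Lemma, applied to $\varphi_0$, gives a sequence of nonempty sets $Z'_\xi\subseteq Z_\xi$ with $Z'_\xi\in S({<}\g)$. Let
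\[ d'_\xi(s)=\sup\{\rho_{\xi,s}(Y_r(s)):r\in Z'_\xi,\ s\in\dom(Y_r)\}. \]
The supremum is over a $\g^*$-Suslin set of codes, so $d'_\xi(s)<d_\xi(\s)$. Any single $r\in Z'_\xi$ shows that $d'_\xi$ almost everywhere dominates a representative of $v_\xi$. Deciding $d'_\xi$ by the least possible $p$ gives a smaller sequence.
\end{proof}

\begin{lemma}\label{range}
Every bounded $F:\wp_{\omega_1}(\g)\rightarrow\Omega$ is almost everywhere equal to a function whose range has size $<\g^\dagger$.
\end{lemma}
\begin{proof}
Among the functions with range of size $<\g^\dagger$, let $d$ have the least class $\geq[F]$. Suppose $[d]>[F]$. Write $d(\s)=\theta_{i(\s)}$ with $i(\s)<\g_1$, where $\g_1<\g^\dagger$ is a limit Suslin cardinal. By minimality we may assume that the $\theta_i$ are limit ordinals.

Suppose $\cf(d(\s))<\g^\dagger$ almost everywhere. These cofinalities are then almost everywhere bounded below $\g^\dagger$. After shifting the indices $i$ above this bound, apply Lemma \ref{square} to the distribution of $i(\s)$. The function $\s\mapsto\min(A_{i(\s)}\setminus F(\s))$ contradicts the choice of $d$.

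So we may assume $\cf(\theta_i)\geq\g^\dagger$ for all $i$. Choose Steel norms $\rho_{i,t}$ onto $\theta_i$, for almost all $t\in\g_1^\omega$. Let $P_i$ be the set of $r\in D^{\g_1}$ such that $\rho_{i,t}(Y_r(t))$ is defined and has a constant value $\rho_i(r)$ for $t\in\dom(Y_r)$. By Lemma \ref{sections}, $\rho_i$ maps $P_i$ onto $\theta_i$.

We claim that $\rho_i$ is bounded on each $Z\subseteq P_i$ in $S({<}\g^\dagger)$. For each $t$, the ordinals $\rho_{i,t}(Y_r(t))$ with $r\in Z$ and $t\in\dom(Y_r)$ have a least bound $b(t)<\theta_i$. Choose codes for the $b(t)$ in one fixed Steel norm onto $\theta_i$, and restrict this choice to some $Y_{r'}$. The range of $Y_{r'}$ is in $S({<}\g^\dagger)$, so $b$ is bounded on $\dom(Y_{r'})$. This domain meets every $\dom(Y_r)$, which proves the claim.

Now choose, as a function of $s\in\g^\omega$, a $\varphi_0$-code for $i(\s)$ together with a $\rho_{i(\s)}$-code for $F(\s)$. Restrict this function to some $Y_r$. By the claim, for each $i$ the values $F(\s)$ with $s\in\dom(Y_r)$ and $i(\s)=i$ have a least bound $b_i<\theta_i$. The function $\s\mapsto b_{i(\s)}$ contradicts the choice of $d$.
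\end{proof}

\begin{proposition}\label{glue}
Let $\k<\Omega$ be a limit Suslin cardinal. Suppose that every $\l<\k$ is stable, and that $\B_{\k'}$ is coded for every Suslin $\k'<\k$. Then $\B_\k$ is coded.
\end{proposition}
\begin{proof}
A countable union of coded sets is coded, so assume $\cf(\k)>\omega$. As $\k<\Omega$, it is singular. Fix a limit Suslin $\g>\cf(\k)$ with $\g^\dagger<\k$, and a cofinal map $c:\g\rightarrow\k$ whose values are Suslin cardinals. Let $\k_\s=\sup c[\s]<\k$. It suffices to code the union of the blocks with $\l\geq\g^\dagger$. Let $\a$ lie in such a block.

For (C1), choose witnesses $(E^s_\b)_\b$ to (C1) for $\B_{\k_\s}$, and let
\[ E_\a=\{r\in D^\g:Y_r(s)\in E^s_\a\text{ for almost all }s\}. \]
Given $A\subseteq\B_\k$, choose a code for $A\cap\k_\s$ as a function of $s$. Any $r$ such that this function extends $Y_r$ codes $A$ on our blocks.

We check that $E_\a\in\bD_\d$. Let $\bP$ be as in Review \ref{rev:suslin}(3), and take $Q\in\bP$ such that $\exists y\,Q(t,x,y)$ is universal for $S(\l)$. Fix $r_0$ such that $Y_{r_0}(s)$ is an index for $E^s_\a$ whenever it is defined. By Lemma \ref{sections}, applied to a choice of witnesses $y$, we have $r\in E_\a$ iff $r\in D^\g$ and
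\[ \exists r'\in D^\g\ \forall s\in\dom(Y_{r_0})\cap\dom(Y_r)\cap\dom(Y_{r'})\quad Q(Y_{r_0}(s),Y_r(s),Y_{r'}(s)). \]
This is in $\exists^\bR\bP=S(\l)$. Next, $r\in D^\g\setminus E_\a$ iff there is $p$ such that $Y_r(s)\notin E^s_\a$ for almost all $s\supseteq p$. The same computation puts this in $S(\l)$.

For (C2), fix $H$ and choose sequences of injections $e^s_\a:H(\a)\rightarrow\cl(\a)$, $\a\in\B_{\k_\s}$. Send $\b<H(\a)$ to the least $p$ deciding $s\mapsto e^s_\a(\b)$, paired with the class of the decided function. This injects $H(\a)$ into $\g^{<\omega}\times j_\g(\cl(\a))$, uniformly in $\a$.

By Lemma \ref{range}, each member of $j_\g(\cl(\a))$ has the form $[h\circ i]$, where $i$ is bounded below $\g^\dagger$ and $h:\g^\dagger\rightarrow\cl(\a)$. It is determined by $[i]<\g^\dagger$ together with $[h]_U$, where $U$ is the distribution of $i$. By Lemma \ref{stable}, $[h]_U<j_U(\cl(\a))=\cl(\a)$. Taking the least such pair injects $j_\g(\cl(\a))$ into $\g^\dagger\times\cl(\a)$. The canonical pairing function on $\cl(\a)$ now gives (C2).
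\end{proof}

\section{The proof of Theorem \ref{polarized}}\label{sec:proof}

Until Section \ref{sec:induction} we fix a Suslin cardinal $\k<\Omega$ of uncountable cofinality. We assume that $\B_\k$ is coded and that every $\l<\k$ is stable.

\subsection{An outline}

We must show that the next Suslin cardinal is stable. This will follow from a structural fact. Call $X\subseteq\k$ \textit{discrete} if $\sup(X\cap\xi)<\xi$ for all $\xi\in X$. Call it \textit{laddered} if there is a function that assigns to each $\xi\in X$ an $\omega$-sequence strictly increasing to $\xi$. An ordinal $c<K(\k)$ is \textit{tame for $K$} if $c\in K(X)$ for some discrete laddered $X$.

\begin{theorem}\label{tame}
For every iterated ultrapower $K$, every $c<K(\k)$ of cofinality $\omega$ is tame for $K$.
\end{theorem}

We take the least counterexample $c$. It is a limit of all the clubs that $K$ provides in some ordinal $\theta\geq c$. After extending $K$ we arrange that $\theta$ is the top of a block in the sense of $K$. Then we remove the outermost ultrapower from $K$. This turns $c$ into a well-ordered family of tame points that guesses clubs. By the polarized partition relation, such a family would bound every real by one of countably many reals.

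\subsection{Systems of intervals}

Fix $K$ and a limit ordinal $c<K(\k)$. Consider families of pairwise disjoint intervals $(\g,\theta]\subseteq\k+1$ such that $c$ lies in an interval of the image of the family under $K$. Choose a family for which the right endpoint of that interval is least. We call it a \textit{minimal system} for $(K,c)$. In this subsection and the next, $\g$ denotes a left endpoint. ``Almost every interval'' refers to $\tp_K(c)$. We may assume that all right endpoints are limit ordinals. A \textit{club system} is a set $C$ whose trace on each $(\g,\theta)$ is closed and cofinal.

For every club system $C$,
\begin{equation}\label{limit}
c\text{ is a limit point of }K(C).
\end{equation}
Otherwise the gaps of $C$ would give a smaller right endpoint. By considering final segments we get a useful consequence: any function that picks an ordinal below $\theta$ for each interval has its $K$-value at the interval of $c$ below $c$.

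Say the system is \textit{singular} if there is a sequence of sets, one for each interval, that are almost always cofinal in $\theta$ and of order type $<\theta$. By taking closures, we may assume that they form a club system. Let
\[ S=\{\xi\leq\k:\xi\text{ is a limit and }\cl(\b)\leq\xi\text{ for all }\b<\xi\}. \]
The set $S$ is closed, and by stability it is unbounded in every block contained in $\k$.

\begin{lemma}\label{endpoints}
If a minimal system is not singular and $\theta\in S$ for almost every interval, then almost every $\theta$ is the top of a block.
\end{lemma}
\begin{proof}
We show that the system is singular in each of the other cases.

\medskip\noindent\textbf{Case 1.} Almost every $\theta$ is a limit Suslin cardinal.

Since $\theta<\Omega$, it is singular. Index the interval by the ordinal $\xi<\theta$ that codes the pair $(\g,\cf(\theta))$. If $\xi^\dagger\leq\theta$ almost always, apply Lemma \ref{square}. Otherwise $\theta$ is not a limit of limit Suslin cardinals, and the last $\omega$ Suslin cardinals below it form a cofinal set. This case does not use $\theta\in S$.

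\medskip\noindent\textbf{Case 2.} Almost every $\theta$ is $\l$ or $\cl(\l)$ for some block $[\l,\d)$, and Case 1 fails.

Then $\cf(\theta)=\omega$. Let $b\leq\theta$ be largest such that $b=0$ or $b$ is a limit of limit Suslin cardinals. There are only countably many possible positions for $\theta$ relative to $b$, so $\theta$ is almost always a function of $b$. If $b$ is almost always $0$, we are done. Otherwise, by Lemma \ref{square} it is enough to show that $b$ is almost always a function of some $\xi<b$, for then $\xi^\dagger\leq b\leq\theta$.

Let $b^K$ be the $K$-value of $b$ at the interval of $c$. Take a minimal system for $(K,b^K)$, with intervals $(\g_1,\theta_1]$. If $b=\theta_1$ almost always, take $\xi=\g_1$. If not, (\ref{limit}) shows that Suslin cardinals are almost always cofinal in $\theta_1$. Case 1 gives a club system $C$ of order types $<\theta_1$, and these order types are almost always below $b$. As $b\in C$, it is determined by $\g_1$ and its position in $C\cap(\g_1,\theta_1)$. Let $\xi<b$ code this pair.

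\medskip\noindent\textbf{Case 3.} Almost every $\theta$ lies in some $(\l,\d)$ and differs from $\cl(\l)$.

We may assume $\g\geq\l$. As $\theta\in S$, we have $\cl(\l)<\theta$ and $\cl(\g)\leq\theta$. If $\cl(\g)<\theta$, then (C2) injects $\theta$ into $\cl(\g)$, uniformly in the interval, and this gives a cofinal set of order type $\leq\cl(\g)$. If $\cl(\g)=\theta$, the ordinals $K_\iota(\g+n)$ with $K_\iota\in\K_\l$ are cofinal in $\theta$. The pairs $(\iota,n)$ have order type $<\d$ by Lemma \ref{stable}, so (C2) injects them uniformly into $\cl(\l)$. This gives a cofinal set of order type $\leq\cl(\l)$.

\medskip
The only remaining possibility is that $\theta$ lies strictly between a Suslin cardinal of uncountable cofinality and the next Suslin cardinal. By Review \ref{rev:measures}(4), no such ordinal is in $S$.
\end{proof}

\subsection{The proof of Theorem \ref{tame}}

Suppose the theorem fails. Let $c$ be the least ordinal of cofinality $\omega$ such that, for some $K$, $c<K(\k)$ and $c$ is not tame for $K$. Call such a $K$ \textit{bad}.

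\begin{lemma}\label{nonsingular}
If $K$ is bad, then no minimal system for $(K,c)$ is singular.
\end{lemma}
\begin{proof}
Suppose $C$ is a club system whose order types $\bar\theta$ are almost always less than $\theta$. Let $\bar c$ be the order type of the part of $K(C)$ that lies in the interval of $c$ and below $c$. By (\ref{limit}) and its consequence, $\cf(\bar c)=\omega$ and $\bar c<c$. So $\bar c\in K(X)$ for some discrete laddered $X$.

If $c$ is the right endpoint of its interval, then $\bar\theta\in X$ almost always. The ladders on $X$ transfer along $C$ to the right endpoints, which form a discrete set. So $c$ is tame, a contradiction.

Otherwise, for each interval take the closure of $X\cap\bar\theta$ in $\bar\theta$ if this set is cofinal, and the final segment of $\bar\theta$ above it if not. Transfer these sets along $C$. Since $\bar c$ is an isolated point of $K(X)$, the resulting club system violates (\ref{limit}).
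\end{proof}

\begin{lemma}\label{closed}
There is a bad $K$ with $c\in K(S)$. For every such $K$, almost every right endpoint of a minimal system for $(K,c)$ is the top of a block.
\end{lemma}
\begin{proof}
Let $K$ be bad, fix a minimal system, and suppose $\theta\notin S$ almost always. For each such interval choose the least $\b<\theta$ and index $\iota$ with $K_\iota\in\K_{|\b|}$ and $\theta<K_\iota(\b)$. The $K$-value of $\b$ is below $c$, so $c\notin K(S)$. By Lemmas \ref{endpoints} and \ref{nonsingular}, this proves the second assertion.

Continuing, let $K'$ be the extension of $K$ by the $K$-value of $\iota$. Then $c<K'(\k)$, and $\tp_{K'}(c)<_k\tp_K(c)$ by (\ref{descent}). Moreover $K'$ is bad. For if $c\in K'(X)$ with $X$ discrete and laddered, then the union $X'$ of the sets $K_\iota(X)\cap(\g,\theta]\cap\k$ is discrete and laddered, and $c\in K(X')$.

So if we choose a bad $K$ with $\tp_K(c)$ Ketonen minimal, then $\theta\in S$ almost always. By Lemma \ref{endpoints} the right endpoints are tops of blocks. Then $S$ is a club system, and $c\in K(S)$ by (\ref{limit}).
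\end{proof}

Fix a bad $K$ with $c\in K(S)$ of the least possible depth, and a minimal system. From now on a \textit{club sequence} is a set $C\subseteq\B_\k$ that is club in every block. Club sequences are closed under countable intersections. By Lemma \ref{closed} and (\ref{limit}), $c$ is a limit point of $K(C)$ for each of them.

For $b<c$, the ordinals $\min(K(C)\setminus(b+1))$ are bounded below $c$ as $C$ varies. Otherwise, since $\cf(c)=\omega$, the intersection of countably many club sequences would have an image that misses $(b,c)$. So there is a sequence $(c_n)$ increasing to $c$ such that
\begin{equation}\label{guess}
K(C)\cap(c_n,c_{n+1})\neq\emptyset\quad\text{for all club sequences }C\text{ and all }n.
\end{equation}

The identity is not bad, so $K=\prod_\mu K_\a$ with each $K_\a$ of smaller depth. Let $\a\mapsto c^\a$ represent $c$, and let $\a\mapsto c^\a_n$ represent $c_n$. For almost every $\a$, the $c^\a_n$ increase to $c^\a$, and $c^\a\in K_\a(S)\cap K_\a(\k)$. Also $c^\a\leq c$ almost everywhere, since $c\leq j_\mu(c)$. By the minimality of $c$ and of the depth, $c^\a$ is tame for $K_\a$. We consider only such $\a$.

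By tameness, the ordinals of the form $K_\a(f)(c^\a)$ are cofinal in $c^\a$. Round each $c^\a_n$ up to the least such ordinal. List the results in increasing order without repetitions, and let $(e^\a_k:k<\omega)$ consist of every second term. Each interval $(e^\a_k,e^\a_{k+1}]$ contains some $(c^\a_n,c^\a_{n+1})$. No choices were made, so we have a well-ordered family $(\vec e^{\,\a})_\a$.

Say $H\in\prod_{\xi\in\B_\k}\d(\xi)$ is \textit{caught} if there are $\a$, an ordinal $a$ and $m<\omega$ such that
\[ \sup_kK_\a(H)(a+k)=c^\a\qquad\text{and}\qquad K_\a(H)(a+k)\leq e^\a_{k+m}\text{ for all }k<\omega. \]
By Lemma \ref{martin} there is a club sequence $C$ such that all or none of the functions of the correct type with values in $C$ are caught. The next two lemmas give the desired contradiction.

\begin{lemma}
Some function of the correct type with values in $C$ is caught.
\end{lemma}
\begin{proof}
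Let $C'$ be the club sequence of limit points of $C$ within the blocks. By (\ref{guess}) there is $\a$ such that $K_\a(C')$ meets every $(e^\a_k,e^\a_{k+1}]$, and such that $c^\a$ lies in an interval $(\l,\d]$ in the sense of $K_\a$. Choose $f_k$ with $e^\a_k=K_\a(f_k)(c^\a)$, and a discrete laddered $X$ with $c^\a\in K_\a(X)$.

After shrinking $X$, there is $m$ such that the following hold for all $\xi\in X$:
\begin{enumerate}
\item the $f_k(\xi)$ strictly increase to $\xi$, and $C'$ meets each $(f_k(\xi),f_{k+1}(\xi)]$;
\item $f_m(\xi)>\sup(X\cap\xi)$, and $f_m(\xi)$ lies in the same block as $\xi$.
\end{enumerate}
Let $y_k(\xi)$ be the supremum of the first $\omega$ elements of $C$ above $f_{k+m}(\xi)$. Then $y_k(\xi)\leq f_{k+m+1}(\xi)$. The points $y_k(\xi)$ form a discrete laddered subset of $C$, in which the points belonging to one $\xi$ are consecutive. In each block where this set is bounded, add the isolated points of $C'$ above its supremum.

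Let $H$ enumerate the resulting set block by block. It has the correct type, and $\a$ and $m+1$ witness that it is caught.
\end{proof}

\begin{lemma}
Some function of the correct type with values in $C$ is not caught.
\end{lemma}
\begin{proof}
Fix any $H$ of the correct type with values in $C$. For strictly increasing $r\in\omega^\omega$ and limit $\xi\in\B_\k$, let $H_r(\xi+k)=H(\xi+r(k))$. Each $H_r$ has the correct type.

For each $\a$ there is at most one limit ordinal $a_\a$ with $\sup_kK_\a(H)(a_\a+k)=c^\a$. If it exists, let $b_{\a,m}(k)$ be the least $l$ such that $K_\a(H)(a_\a+l)>e^\a_{k+m}$. If $\a$, $a$ and $m$ witness that $H_r$ is caught, then $a\in[a_\a,a_\a+\omega)$, and $r(k)<b_{\a,m}(k)$ for all $k$.

The reals $b_{\a,m}$ form a well-orderable set, which is countable by ${\sf AD}$. So $H_r$ is not caught if $r$ grows fast enough.
\end{proof}

This completes the proof of Theorem \ref{tame}.

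\subsection{Stability of the next Suslin cardinal}

Let $\l$ now be the least Suslin cardinal above $\k$, and let $\d=\l^+$.

\begin{lemma}\label{single}
$j_U(\k)\leq\l$ for every measure $U$ on $\k$. Hence there are at most $\l$ measures on $\k$.
\end{lemma}
\begin{proof}
First we show that if $E_\xi\in\bD_\d$ for $\xi<\k$, then $E=\{x:\{\xi:x\in E_\xi\}\in U\}$ is in $\bD_\d$. Let $t_\xi(z)$ be the set of $e$ such that the $e$th Turing program computes from $z$ a member of $E_\xi$. Let $R(z,y)$ say that $y\in2^\omega$ is recursive in no $t_\xi(z)$. Then $R\in\bD_\d$, and its sections are cocountable.

The relation $R$ has a scale whose norms are bounded in $\d$ and have level sets in $\bD_\d$. Given $z$, successively choose the least proper extensions $u_0\subset u_1\subset\cdots$ such that the $n$th norm of $(z,y)$ is constant for comeager many $y\supseteq u_n$. Then $F(z)=\bigcup_nu_n$ satisfies $R(z,F(z))$. By the additivity of category $\bD_\d$ is closed under category quantifiers, so $\{(z,n):F(z)(n)=1\}\in\bD_\d$.

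If $E\notin\bD_\d$, then by Wadge's lemma this set reduces to $E$ by a map recursive in some $z$. But $E$ agrees with some $E_\xi$ on the reals recursive in $z$. So $F(z)$ is recursive in $t_\xi(z)$, a contradiction.

By (C1), reals $x$ code all functions $f_x:\k\rightarrow\k$ in such a way that ``$f_x(\xi)<f_y(\xi)$'' is $\bD_\d$ for each $\xi$. Hence $j_U(\k)$ is the length of a $\bD_\d$ prewellordering, and $j_U(\k)<\d$.

It remains to show that $j_U(\k)$ is a cardinal. It is the supremum of the ordinals $[\xi\mapsto\d_\xi]_U$, where $[\l_\xi,\d_\xi)\subseteq\k$ are blocks with $\xi<\d_\xi$. Transport $U$ by the injection $\xi\mapsto\l_\xi+\xi$. It then suffices to show that $\rho=[\a\mapsto\d(\a)]_U$ is a cardinal when $U$ concentrates on $\B_\k$.

Suppose $\Phi$ injects $\rho$ into $[g]_U<\rho$. Partition the $H$ of the correct type according to whether
\[ \Phi([\a\mapsto H(2\cdot\a)])<\Phi([\a\mapsto H(2\cdot\a+1)]), \]
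and let $C$ be homogeneous. Let $b(\a)$ be the ordinal sum of $g(\b)+\omega$ over the $\b<\a$ in the block of $\a$. For $f<g+\omega$ let $H_f(\a)$ be the $\omega\cdot(b(\a)+f(\a)+1)$th element of $C$ in that block.

If $f<f'$ everywhere, then interleaving $H_f$ and $H_{f'}$ gives a function of the correct type. So $[f]\mapsto\Phi([H_f])$ is strictly monotone on $[g]+\omega$. It cannot be decreasing, because the ordinals are well-founded. It cannot be increasing, because its values are below $[g]$. This contradiction proves the first assertion, and Lemma \ref{count} gives the second.
\end{proof}

\begin{proposition}\label{next}
$\l$ is stable.
\end{proposition}
\begin{proof}
Suppose $K(\k)\geq\d$. By Lemma \ref{single}, $\tp_K(c)$ is constant on an $\omega$-club of $c<\d$. By Theorem \ref{tame} this type contains a discrete set $X$. Then the discrete set $K(X)$ contains an $\omega$-club, which is absurd. So $K(\k)<\d$ for every $K$.

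If these ordinals were unbounded in $\d$, there would be $K_\xi$ of one fixed depth with $K_\xi(\k)>\xi$ for all $\xi<\d$. Their ultraproduct by the $\omega$-club measure would send $\k$ above $\d$. Thus $\sup_KK(\k)<\d$.

Finally, each $K$ is continuous at $\l$. So Review \ref{rev:measures}(4) gives $K(\l)\leq\sup_UK(j_U(\k))$, and each $K\circ j_U$ is an iterated ultrapower.
\end{proof}

\subsection{The induction}\label{sec:induction}

We show by induction on Suslin cardinals $\k<\Omega$ that $\B_\k$ is coded, and that $\k$ is stable if $\cf(\k)=\omega$. The case $\k=\omega$ is trivial. The case $\k=\omega_1$ was recalled before Lemma \ref{martin}.

If $\k=\l^+>\omega_1$ is the top of a block, apply Proposition \ref{oneblock} to that block. If $\k$ is the next Suslin cardinal after one of uncountable cofinality, there is no new block, and Proposition \ref{next} gives stability. If $\k$ is a limit Suslin cardinal, apply Proposition \ref{glue}. When such a limit has cofinality $\omega$, it is a countable supremum of stable cardinals, so every $K$ fixes it and it is stable. This completes the induction.

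Finally, drop the assumption $V=L(\bR)$. By the Coding Lemma every subset of $\Omega^{L(\bR)}$ lies in $L(\bR)$. So $V$ and $L(\bR)$ agree about $\Omega$ and the Suslin cardinals below it. The witnesses to (C1) and (C2), with $\cl$ computed in $L(\bR)$, remain witnesses in $V$. Applying Lemma \ref{martin} in $V$ proves Theorem \ref{polarized}, and hence Theorem \ref{main}. \qed

\end{document}
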